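\documentclass[english]{amsart}

\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage{babel}

\newtheorem{lemma1}{}[section]
\newenvironment{lemma}{\begin{lemma1}{\bf Lemma.}}{\end{lemma1}}
\newenvironment{theorem}{\begin{lemma1}{\bf Theorem.}}{\end{lemma1}}
\newenvironment{proposition}{\begin{lemma1}{\bf Proposition.}}{\end{lemma1}}
\newenvironment{remark}{\begin{lemma1}{\bf Remark.}\rm}{\end{lemma1}}
\newenvironment{definition}{\begin{lemma1}{\bf Definition.}}{\end{lemma1}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\upX}{\tilde{X}}
\newcommand{\upY}{\tilde{Y}}
\newcommand{\upF}{\tilde{F}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Alb}{Alb}

\title{Projective manifolds with few twisted symmetric differentials}
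\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a projective manifold with infinite fundamental group, and let $d$ be the dimension of its Shafarevich variety.
We construct finite sets $B_m\subset\pi_1(X)$ with at least $cm^d$ elements such that the size of $B_m^{-1}B_m$ is bounded by a multiple of the number of twisted symmetric differentials of degree less than $2m$.
Using the structure theory of approximate groups we deduce that $\pi_1(X)$ is almost abelian of rank $2d$ whenever this number has the smallest possible order of growth. The criterion also applies to manifolds of general type.
At the other extreme, we prove that a K\"ahler hyperbolic manifold whose fundamental group has rapid decay has big cotangent bundle.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Which geometric conditions force the fundamental group of a projective manifold $X$ to be almost abelian?
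Claudon and H\"oring \cite{CH10} showed that in dimension three it is enough that the universal cover can be compactified, and they reduced the same statement in higher dimension to Campana's abelianity conjecture (see also \cite{Nak99,CHK13}).
A proof of that conjecture has now been announced \cite{OAI26}.
It concerns special manifolds, that is, manifolds on which no line subbundle of any $\Omega^p_X$, $p>0$, has Kodaira dimension $p$.

This says nothing about manifolds of general type, although many of them, for instance double covers of abelian varieties with smooth ample branch divisor in dimension at least two, have an infinite abelian fundamental group.
One expects the symmetric powers of $\Omega_X$ to be more sensitive than the exterior powers.
The basic result in this direction is due to Brunebarbe, Klingler and Totaro.

\begin{theorem} \cite[Thm.0.1]{BKT13} \label{theoremBKT}
Let $X$ be a compact K\"ahler manifold. If $\pi_1(X)$ has a finite-dimensional representation with infinite image over some field, then $H^0(X,S^m\Omega_X)\neq 0$ for some $m>0$.
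\end{theorem}

Esnault asked whether this holds as soon as $\pi_1(X)$ is infinite.
In this paper we allow a twist by one fixed ample line bundle, and we relate the growth of the resulting spaces of sections to the structure of the group. No linearity is assumed.

Let $\rho:\pi_1(X)\to\Gamma$ be a surjection onto an infinite group, and let $d\geq1$ be the dimension of the base of the associated Shafarevich map (cf. Section \ref{subsectionreduction}).
Let $\sE\subset\Omega_X$ be the saturated subsheaf of rank $d$ of forms vanishing on its general fibres. For an ample line bundle $A$ we set
$$
N_A(m):=\sum_{0\leq j<m}h^0\bigl(X,S^{[j]}\sE\otimes A\bigr),
$$
where $S^{[j]}$ denotes the reflexive symmetric power. Note that $S^{[j]}\sE\subset S^j\Omega_X$, with equality if $\rho$ is generically large.

\begin{theorem} \label{theoremgrowth}
Let $X$ be a projective manifold and $\rho:\pi_1(X)\to\Gamma$ a surjection onto an infinite group. There exist an ample line bundle $A$ and $c>0$ such that the following holds:
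\begin{enumerate}[(1)]
\item $N_A(m)\geq c\,m^d$ for all large $m$;
\item if $\Gamma$ is not almost nilpotent, then $N_A(m)/m^d\to\infty$;
\item if $\Gamma$ is not amenable, there is $a>0$ such that $N_A(m)\geq m^{d+a}$ for all large $m$.
\end{enumerate}
\end{theorem}

For $\Gamma=\pi_1(X)$ we can describe the extremal case.

\medskip
\noindent{\bf Hypothesis (S).}
{\em $X$ is a projective manifold with infinite fundamental group and, for $\Gamma=\pi_1(X)$ and every ample line bundle $A$,
$$
\liminf_{m\to\infty}\ m^{-d}N_A(m)<\infty .
$$}

\begin{theorem} \label{theoremabelian}
Let $X$ be a projective manifold satisfying (S). Then (up to finite \'etale cover) $\pi_1(X)\simeq\Z^{\oplus 2d}$, the Albanese map is surjective, and its Stein factorisation is the Shafarevich map of $X$.
\end{theorem}

The hypothesis does not imply that $X$ is special: it holds for the double covers mentioned above (Remark \ref{remarkexamples}).
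Thus Theorem \ref{theoremabelian} is not a case of the abelianity conjecture.

The same method reaches the largest possible order of growth for a class of manifolds which are far from abelian varieties.
Recall that a compact K\"ahler manifold is \emph{K\"ahler hyperbolic} if some K\"ahler form has a bounded primitive on the universal cover \cite{Gro91}, and that $\Omega_X$ is \emph{big} if $\sO(1)$ is big on $\PP(\Omega_X)$.

\begin{theorem} \label{theorembig}
Let $X$ be a K\"ahler hyperbolic manifold whose fundamental group has the rapid decay property (cf. Definition \ref{definitionRD}). Then $\Omega_X$ is big.
\end{theorem}

These results fall short of an answer to Esnault's question.
Theorems \ref{theoremabelian} and \ref{theorembig} produce untwisted symmetric differentials at the two ends of the range of possible growth rates, but in between we cannot remove the twist.
We also do not know if the rapid decay assumption is needed, or if one can take $a$ arbitrarily close to $1$ in Theorem \ref{theoremgrowth}(3).

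\subsection{Outline of the paper}

All three theorems come from one statement about finite subsets of $\Gamma$.

\begin{theorem} \label{theoremsets}
In the situation of Theorem \ref{theoremgrowth} there exist an ample line bundle $A$, constants $c,C>0$ and finite sets $B_m\subset\Gamma$ such that for all large $m$:
\begin{enumerate}[(1)]
\item $|B_m|\geq c\,m^d$;
\item $B_m$ contains all elements of word length at most $c\log m$;
\item $|B_m^{-1}B_m|\leq C\,N_A(2m)$.
\end{enumerate}
\end{theorem}

Let $\upX\to X$ be the cover with group $\Gamma$.
The set $B_m$ records the fundamental domains containing a point at which all $L^2$ sections of a fixed positive line bundle become small, once they are required to vanish to order $m$ at a very general point.
A Monge--Amp\`ere mass computation gives the lower bound for $|B_m|$.
For the upper bound we use the cover $W=(\upX\times\upX)/\Gamma$ of $X\times X$. It contains a compact copy of the diagonal, whose conormal bundle is $\Omega_X$.
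A section on $W$ which vanishes to order $2m$ along this diagonal is small at points indexed by $B_m^{-1}B_m$, and the number of such points is controlled by the number of linear conditions imposed.
This is done in Section \ref{sectionsets}.

Under the hypothesis (S) the sets $B_m$ therefore have bounded doubling along a subsequence, and the theorem of Breuillard, Green and Tao \cite{BGT12} applies.
In Section \ref{sectionhyperbolic} we show that on a K\"ahler hyperbolic manifold a positive proportion of $B_m$ lies in a ball of radius $O(m^\delta)$, for any $\delta>0$. Rapid decay then makes $|B_m^{-1}B_m|$ almost as large as $|B_m|^2$.

Several ingredients have well-known antecedents.
The use of $L^2$ sections to pass from an infinite fundamental group to positivity of $\Omega_X$ goes back to Gromov and Campana \cite{Gro91,Cam95a}, and it also appears in \cite{CH10}.
Napier and Ramachandran \cite{NR98} bound the degree of a cover by restricting $L^2$ sections to the formal neighbourhood of a compact subvariety.
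The sets $B_m$ are coarse versions of the forbidden regions of partial Bergman kernels and of Hele-Shaw domains \cite{Ber09,RWN15}.
The last step, from bounded doubling to almost nilpotence, is the argument used in \cite{BGT12} for Gromov's theorem and the Margulis lemma.
What seems to be new is the inequality in Theorem \ref{theoremsets}(3).

\section{Notation and basic results}

Manifolds and covers are connected, $n=\dim X$, and $dd^c=\frac{i}{2\pi}\partial\bar\partial$.
A group is \emph{almost} abelian (or nilpotent) if it has such a subgroup of finite index.
The letters $c$ and $C$ denote positive constants which may change from line to line. They never depend on $m$.

\subsection{The Shafarevich map} \label{subsectionreduction}

By \cite{Cam94,Kol93} there is an almost holomorphic fibration $X\dashrightarrow \mathrm{Sh}_\rho(X)$ with the following two properties.
The fundamental group of a general fibre has finite image in $\Gamma$.
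If $Z\subset X$ is an irreducible subvariety through a very general point, and the fundamental group of its normalisation has finite image in $\Gamma$, then $Z$ lies in the fibre through that point.
We have $d=\dim \mathrm{Sh}_\rho(X)$, and $\rho$ is \emph{generically large} if $d=n$.

Denote by $\pi:\upX\to X$ the cover with group $\Gamma$.
The second property shows that an irreducible compact analytic subset of $\upX$ through a very general point is mapped by $\pi$ into a fibre.

We will need the following consequence of a theorem of Campana on nilpotent quotients.

\begin{theorem} \cite{Cam95b} \label{theoremcampana}
Let $X$ be a compact K\"ahler manifold such that $\pi_1(X)$ is torsion-free nilpotent, and let $Y$ be a smooth model of the image of its Albanese map. Then $\pi_1(X)\to\pi_1(Y)$ is injective.
\end{theorem}

\subsection{Product sets}

We fix a finite symmetric generating set $\Sigma\subset\Gamma$ containing $1$, so $\Sigma^r$ is the ball of radius $r$.

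\begin{theorem} \cite[Cor.1.7]{BGT12} \label{theoremBGT}
For every $K\geq1$ there is an integer $k(K)$ with the following property.
Let $P$ and $Q$ be finite non-empty subsets of a group such that $|PQ|\leq K|P|^{1/2}|Q|^{1/2}$.
Then $P$ is covered by $k(K)$ right cosets of an almost nilpotent subgroup.
\end{theorem}

\begin{definition} \cite{Jol90} \label{definitionRD}
The group $\Gamma$ has the \emph{rapid decay property} if there are $C,s>0$ such that
$$
\|f*g\|_2\leq C(1+r)^s\,\|f\|_2\,\|g\|_2
$$
for all $r$, all $f$ supported in $\Sigma^r$ and all $g\in\ell^2(\Gamma)$.
\end{definition}

Hyperbolic groups have this property, and it passes to direct products and finitely generated subgroups. We refer to \cite{Cha17} for further examples.

\subsection{Tools from $L^2$ theory}

Let $M$ be an \'etale cover of a projective manifold, and let $E$ be the pull-back to $M$ of a hermitian line bundle with positive curvature form $\theta$.
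We use $\theta$ as a K\"ahler metric, and denote by $H=H^0_{(2)}(M,E)$ the Hilbert space of holomorphic $L^2$ sections.
For a closed subspace $V\subset H$ with orthonormal basis $(s_j)$ we set
$$
\beta_V(x):=\sum_j|s_j(x)|^2=\max\bigl\{|s(x)|^2 \ \big|\ s\in V,\ \|s\|\leq1\bigr\}.
$$

\begin{lemma} \label{lemmabergman}
The function $\beta_V$ is smooth, and:
\begin{enumerate}[(1)]
\item $\beta_V+|d\beta_V|\leq C$, with $C$ independent of $V$;
\item $\int_M(\beta_H-\beta_V)=\codim V$;
\item $\theta+dd^c\log(\beta_V+\delta)\geq0$ for every $\delta>0$;
\item if $E$ is replaced by any sufficiently high power, then $\inf_M\beta_H>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in charts lifted from a finite atlas of the compact base.
In such a chart $\beta_V=\|\Phi\|^2e^{-\varphi}$, where $\Phi=(s_j)_j$ is a holomorphic map to $\ell^2$ and $dd^c\varphi=\theta$.
The mean value inequality bounds $\Phi$ uniformly, and Cauchy's estimates give (1).
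For (2) note that $\beta_H-\beta_V=\beta_{V^\perp}$.
Statement (3) says that $\log(\|\Phi\|^2+\delta e^{\varphi})$ is plurisubharmonic, which is clear.
Statement (4) is the usual construction of peak sections by H\"ormander's estimate on the complete K\"ahler manifold $M$ \cite[Ch.VIII]{Dem12}. Its constants depend only on the charts.
\end{proof}

A \emph{cell decomposition} of $M$ is a partition into Borel sets of uniformly bounded diameter which all have the same positive volume.

\begin{lemma} \label{lemmacount}
Fix a cell decomposition of $M$, and suppose that $\beta_H\geq2\varepsilon_0>0$.
Then the set $\{\beta_V\leq\varepsilon_0\}$ meets at most $C\codim V$ cells, with $C$ independent of $V$.
In particular it is compact if $V$ has finite codimension.
\end{lemma}

\begin{proof}
In each cell meeting this set, choose one point where $\beta_V\leq\varepsilon_0$.
By Lemma \ref{lemmabergman}(1) there is $r>0$, independent of $V$, such that $\beta_H-\beta_V\geq\varepsilon_0/2$ on the balls of radius $r$ around the chosen points.
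The volumes of these balls are bounded below.
A point of $M$ lies in a bounded number of them, since the corresponding cells are disjoint, have the same volume and lie in a ball of fixed radius.
We conclude by Lemma \ref{lemmabergman}(2).
\end{proof}

\section{Finite subsets of the fundamental group} \label{sectionsets}

Let $W:=(\upX\times\upX)/\Gamma$, where $\Gamma$ acts diagonally.
It is an \'etale cover of $X\times X$, and the image $\Delta\subset W$ of the diagonal is a compact submanifold isomorphic to $X$, with conormal bundle $\Omega_X$.

We fix a very general point $x_0\in\upX$ and a relatively compact Borel fundamental domain $D\subset\upX$ containing $x_0$ in its interior.
The sets $\gamma D$ form a cell decomposition of $\upX$.
The images $W_g$ of the sets $D\times gD$, $g\in\Gamma$, form a cell decomposition of $W$. Note that
\begin{equation} \label{equationcells}
\gamma D\times\gamma' D \quad\text{is mapped onto}\quad W_{\gamma^{-1}\gamma'} .
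\end{equation}

By Lemma \ref{lemmabergman} we can fix a very ample line bundle $L$ on $X$, with a metric of positive curvature, and constants $\varepsilon_0,C_0$ such that
$$
0<2\varepsilon_0\leq\beta\leq C_0
$$
for the function $\beta$ of each of the three spaces
$$
H^0_{(2)}(\upX,L),\qquad H:=H^0_{(2)}(\upX,L^2),\qquad H^0_{(2)}(W,L\boxtimes L).
$$
Here and below we omit pull-backs from the notation. We set $\varepsilon:=\varepsilon_0^3/C_0^2\leq\varepsilon_0$.

\begin{definition}
Let $V_m\subset H$ be the space of sections vanishing to order at least $m$ at $x_0$, and write $\beta_m:=\beta_{V_m}$. We set
$$
B_m:=\bigl\{\gamma\in\Gamma \ \big|\ \beta_m(x)\leq\varepsilon \text{ for some } x\in\gamma D\bigr\},
\qquad G_m:=\bigcup_{\gamma\in B_m}\gamma D .
$$
\end{definition}

Since $\codim V_m\leq m^n$, Lemma \ref{lemmacount} gives
\begin{equation} \label{equationupper}
|B_m|\leq Cm^n .
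\end{equation}

\subsection{Sections vanishing at a point} \label{subsectionpoint}

Fix a smooth function $\chi:\R\to\R$ such that $0\leq\chi'\leq1$, $\chi=0$ on $[\log\varepsilon,\infty)$ and $\chi'=1$ on $(-\infty,\log\varepsilon-1]$.
For $\delta>0$ we set
$$
w_{m,\delta}:=\chi\bigl(\log(\beta_m+\delta)\bigr).
$$
This is a smooth non-positive function, and its support is a compact subset of $G_m$.
Let $\theta$ be the curvature form of $L^2$.

\begin{lemma} \label{lemmapotential}
There is $\lambda\geq1$, independent of $m$ and $\delta$, such that $\lambda\theta+dd^cw_{m,\delta}\geq0$.
\end{lemma}

\begin{proof}
With $v=\log(\beta_m+\delta)$ we have
$$
dd^cw_{m,\delta}=\chi'(v)\,dd^cv+\chi''(v)\,dv\wedge d^cv .
$$
The first term is at least $-\theta$ by Lemma \ref{lemmabergman}(3).
The second vanishes unless $\beta_m+\delta\geq\varepsilon/e$, and in that case $|dv|$ is bounded by Lemma \ref{lemmabergman}(1).
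\end{proof}

\begin{proposition} \label{propositionlower}
We have $|B_m|\geq c\,m^d$.
\end{proposition}

\begin{proof}
The base locus $\{\beta_m=0\}$ is an analytic subset of $\upX$, and it is compact by Lemma \ref{lemmacount}.
Its components through $x_0$ are therefore mapped into the fibre $F$ of the Shafarevich map through $\pi(x_0)$.
Choose a smooth complete intersection $Y\subset X$ of dimension $d$ through $\pi(x_0)$ such that $Y\cap F$ is finite (so $Y=X$ if $d=n$), and set $\upY=\pi^{-1}(Y)$.
For every $m$, the point $x_0$ is an isolated zero of $\beta_m|_{\upY}$.

Since $w_{m,\delta}$ has compact support in $G_m$, Stokes' theorem gives
\begin{equation} \label{equationstokes}
\int_{\upY\cap G_m}(\lambda\theta+dd^cw_{m,\delta})^d=\int_{\upY\cap G_m}(\lambda\theta)^d=\lambda^d\,|B_m|\int_Y\theta^d .
\end{equation}
The integrand on the left is non-negative by Lemma \ref{lemmapotential}.

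Fix $m$, and let $\varphi$ be a local potential of $\theta$ on a small coordinate ball of $\upY$ centred at $x_0$.
On this ball and for small $\delta$, the function $w_{m,\delta}$ differs from $\log(\beta_m+\delta)$ by a constant.
As $\delta\to0$ the plurisubharmonic functions $\lambda\varphi+\log(\beta_m+\delta)$ decrease to $\psi:=\lambda\varphi+\log\beta_m$.
The function $\psi$ has an isolated pole at $x_0$, and $\psi\leq m\log|z|^2+O(1)$.
By the continuity of the Monge--Amp\`ere operator along decreasing sequences and the comparison theorem for Lelong numbers \cite[Ch.III, \S4 and \S7]{Dem12}, the lower limit of the left hand side of \eqref{equationstokes} is at least
$$
(dd^c\psi)^d(\{x_0\})\geq m^d .
$$
Since $Y$ and $\lambda$ do not depend on $m$, the statement follows.
\end{proof}

By the Schwarz lemma and the bound $\beta_H\leq C_0$, there is a ball $U\subset D$ around $x_0$ such that
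\begin{equation} \label{equationschwarz}
\beta_m\leq Ce^{-cm}\quad\text{on } U .
\end{equation}

\begin{proposition} \label{propositionball}
For large $m$ we have $\Sigma^r\subset B_m$ whenever $r\leq c\log m$.
\end{proposition}

\begin{proof}
Apply the three-balls theorem along finitely many chains of coordinate balls joining $U$ to the points of the closure of $\Sigma D$.
This gives $\vartheta\in(0,1)$ and $C_1\geq1$ such that
$$
\sup_{\Sigma D}|s|\leq C_1\Bigl(\sup_U|s|\Bigr)^{\vartheta}
$$
for every holomorphic section $s$ of $L^2$ on $\upX$ with $|s|\leq1$.
Since $U\subset D$, translating by $\gamma\in\Gamma$ we obtain
$$
\sup_{\gamma\sigma D}|s|\leq C_1\Bigl(\sup_{\gamma D}|s|\Bigr)^{\vartheta}
\qquad\text{for all } \sigma\in\Sigma .
$$
We iterate these inequalities for $s/\sqrt{C_0}$, where $s\in V_m$ has norm one.
By \eqref{equationschwarz} this yields
$$
\beta_m\leq C\exp(-c\,\vartheta^{r}m)\quad\text{on }\Sigma^rD ,
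$$
with $c$ and $C$ independent of $r$.
If $\vartheta^r\geq m^{-1/2}$ and $m$ is large, the right hand side is smaller than $\varepsilon$.
\end{proof}

\subsection{Sections vanishing along the diagonal}

Let $J_m\subset H^0_{(2)}(W,L\boxtimes L)$ be the space of sections vanishing to order at least $m$ along $\Delta$.
The following is the main observation of the paper.

\begin{proposition} \label{propositionproduct}
We have $|B_m^{-1}B_m|\leq C\codim J_{2m}$.
\end{proposition}

\begin{proof}
Let $\gamma,\gamma'\in B_m$, and choose $x\in\gamma D$ and $y\in\gamma'D$ with $\beta_m(x)\leq\varepsilon$ and $\beta_m(y)\leq\varepsilon$.
We claim that $\beta_{J_{2m}}\leq\varepsilon_0$ at the image of $(x,y)$ in $W$.
By \eqref{equationcells} this point lies in the cell $W_{\gamma^{-1}\gamma'}$, so the statement then follows from Lemma \ref{lemmacount}.

{\em Proof of the claim.}
Let $S\in J_{2m}$ have norm one.
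Its pull-back to $\upX\times\upX$, which we also denote by $S$, satisfies $|S|^2\leq C_0$ and vanishes to order at least $2m$ at $(x_0,x_0)$.
To make it square integrable, choose $\sigma,\tau\in H^0_{(2)}(\upX,L)$ of norm one such that $|\sigma(x)|^2\geq2\varepsilon_0$ and $|\tau(y)|^2\geq2\varepsilon_0$, and set
$$
R:=S\cdot(\sigma\boxtimes\tau)\in H^0_{(2)}(\upX\times\upX,L^2\boxtimes L^2)=H\hat\otimes H .
$$
We have $\|R\|^2\leq C_0$.

The finite-dimensional space $V_m^\perp$ is spanned by the vectors representing the derivatives of order less than $m$ at $x_0$.
Since $R$ vanishes to order at least $2m$ at $(x_0,x_0)$, it is orthogonal to $V_m^\perp\otimes V_m^\perp$.
Hence it lies in the orthogonal sum
$$
(V_m\hat\otimes H)\oplus(V_m^\perp\otimes V_m).
$$
The function $\beta$ of this subspace takes at $(x,y)$ the value
$$
\beta_m(x)\,\beta_H(y)+\beta_{V_m^\perp}(x)\,\beta_m(y)\leq2C_0\varepsilon .
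$$
Therefore
$$
4\varepsilon_0^2\,|S(x,y)|^2\leq|R(x,y)|^2\leq2C_0^2\,\varepsilon=2\varepsilon_0^3 ,
$$
which proves the claim.
\end{proof}

\begin{proposition} \label{propositioncodim}
There is an ample line bundle $A$ such that $\codim J_m\leq C\,N_A(m)$ for all $m$.
\end{proposition}

\begin{proof}
Taking the leading term along $\Delta$ gives injections
\begin{equation} \label{equationleading}
J_\ell/J_{\ell+1}\hookrightarrow H^0(X,S^\ell\Omega_X\otimes L^2).
\end{equation}
If $d=n$ we take $A=L^2$ and are done, so suppose that $d<n$.

Let $X^*\subset X$ be a dense Zariski open subset on which the Shafarevich map is a smooth proper morphism.
Let $x\in\pi^{-1}(X^*)$, let $F$ be the fibre through $\pi(x)$, and let $\upF$ be the connected component of $\pi^{-1}(F)$ through $x$.
Then $\upF$ is compact with trivial normal bundle, and the degree $e$ of $\upF\to F$ does not depend on $x$.
A non-zero section of $L|_{\upF}$ vanishes at any point to order at most
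$$
i_0:=e\,(L^{n-d}\cdot F).
$$
Indeed the direct image of its divisor in $F$ has degree $i_0$ for the very ample bundle $L$.

Let $S\in J_\ell$ with $\ell\geq i_0$.
The value at $\pi(x)$ of its leading term is the part of degree $\ell$ of the Taylor series of $S(x,\cdot)$ at $x$.
Suppose that it is not zero.
Choose coordinates $(u,v)$ centred at $x$ such that $\upF=\{u=0\}$, so $\sE$ is spanned at $\pi(x)$ by $du_1,\dots,du_d$.
Let $j$ be the order of vanishing of $S(x,\cdot)$ along $\upF$.
The leading term along $\upF$ is a non-zero tuple of sections of $L|_{\upF}$, so the Taylor series contains a monomial $u^Iv^{I'}$ with $|I|=j$ and $|I'|\leq i_0$.
Thus $\ell\leq j+i_0$.
On the other hand all its monomials have degree at least $j\geq\ell-i_0$ in $u$.
This shows that over $X^*$ the image of \eqref{equationleading} takes values in
\begin{equation} \label{equationsubbundle}
\bigl(S^{\ell-i_0}\sE\cdot S^{i_0}\Omega_X\bigr)\otimes L^2\subset S^\ell\Omega_X\otimes L^2 .
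\end{equation}

Let $X^\circ\subset X$ be the open set where $\sQ:=\Omega_X/\sE$ is locally free. Its complement has codimension at least two.
Over $X^\circ$ the sheaf \eqref{equationsubbundle} is a subbundle, so it contains the image of \eqref{equationleading}.
It has a filtration with quotients
$$
S^{\ell-i}\sE\otimes S^i\sQ\otimes L^2,\qquad 0\leq i\leq\min(i_0,\ell).
$$
For $\ell<i_0$ the same holds for the whole bundle $S^\ell\Omega_X\otimes L^2$.
Choose $A$ ample and $r$ such that each of the torsion-free sheaves $S^{[i]}\sQ\otimes L^2$, $i\leq i_0$, embeds into $A^{\oplus r}$.
Sections of reflexive sheaves extend from $X^\circ$ to $X$, so
$$
\dim J_\ell/J_{\ell+1}\leq r\sum_{i=0}^{\min(i_0,\ell)}h^0\bigl(X,S^{[\ell-i]}\sE\otimes A\bigr).
$$
Summing over $\ell<m$ we get $\codim J_m\leq r(i_0+1)N_A(m)$.
\end{proof}

Propositions \ref{propositionlower}, \ref{propositionball}, \ref{propositionproduct} and \ref{propositioncodim} together prove Theorem \ref{theoremsets}.

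\subsection{Proof of Theorem \ref{theoremgrowth}}

Let $A$ be given by Theorem \ref{theoremsets}. Since $N_A$ is non-decreasing, it is sufficient to estimate $N_A(2m)$.

(1) This follows from $|B_m^{-1}B_m|\geq|B_m|\geq c\,m^d$.

(2) Suppose that $N_A(2m)\leq Cm^d$ for infinitely many $m$.
Then there is a constant $K$ such that
$$
|B_m^{-1}B_m|\leq K|B_m|
$$
for these $m$. Let $k=k(K)$ be the integer of Theorem \ref{theoremBGT}, and choose such an $m$ so large that $\Sigma^k\subset B_m$.
The set $B_m^{-1}$, and hence $\Sigma^k$, is covered by $k$ right cosets of an almost nilpotent subgroup $\Gamma_0$.

If $\Gamma_0$ had infinite index, the Schreier graph $\Gamma_0\backslash\Gamma$ would be infinite and connected.
Its ball of radius $k$ would then have at least $k+1$ vertices, so $\Sigma^k$ would meet at least $k+1$ right cosets.
Thus $\Gamma_0$ has finite index, and $\Gamma$ is almost nilpotent.

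(3) If $\Gamma$ is not amenable, F\o lner's criterion gives $h>0$ such that $|\Sigma P|\geq(1+h)|P|$ for every finite $P\subset\Gamma$.
With $r=\lfloor c\log m\rfloor$ we have $\Sigma^r\subset B_m^{-1}$, so
$$
C\,N_A(2m)\geq|\Sigma^rB_m|\geq(1+h)^r\,c\,m^d .
$$
The factor $(1+h)^r$ grows like a positive power of $m$. $\square$

\subsection{Proof of Theorem \ref{theoremabelian}}

Note first that (S) passes to a finite \'etale cover $p:X'\to X$.
Indeed $d$ does not change, $\sE$ is replaced by $p^*\sE$, and for every ample $A'$ on $X'$ the vector bundle $p_*A'$ embeds into a direct sum of copies of some ample line bundle.

By Theorem \ref{theoremgrowth}(2) the group $\pi_1(X)$ is almost nilpotent.
We can therefore suppose that it is torsion-free nilpotent.
Let $\alpha:X\to\Alb(X)$ be the Albanese map and $q=\dim\Alb(X)$.
By Theorem \ref{theoremcampana} the fundamental group of a component of a general $\alpha$-fibre has trivial image in $\pi_1(X)$.
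Conversely a general fibre of the Shafarevich map is contracted by $\alpha$, since a finite cover of it lifts to $\C^q$.
Thus the Stein factorisation of $\alpha$ is the Shafarevich map.
In particular $\dim\alpha(X)=d$, and holomorphic $1$-forms are sections of $\sE$.

We claim that $q=d$.
Let $T\subset\C^q$ be the Zariski closure of the image of the differential $T_X\to\C^q$ of $\alpha$.
It is an irreducible cone which spans $\C^q$ and contains a linear subspace of dimension $d$.
If $q>d$, then $\dim T\geq d+1$.
The homogeneous polynomial functions of degree $j$ on $T$ inject into $H^0(X,S^{[j]}\sE)$, so this space has dimension at least $c\,j^d$.
For $A$ very ample we get $N_A(m)\geq c\,m^{d+1}$, a contradiction to (S).

Hence $\alpha$ is surjective. By Theorem \ref{theoremcampana} the group $\pi_1(X)$ embeds into $\pi_1(\Alb(X))$.
It is thus free abelian, of rank $b_1(X)=2d$. $\square$

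\begin{remark} \label{remarkexamples}
(a) Let $f:X\to T$ be a double cover of an abelian variety of dimension $n\geq2$, branched along a smooth ample divisor $B$, and let $R\subset X$ be the ramification divisor.
Then $K_X=\sO_X(R)$ is ample and $d=n$. Let us check that $X$ satisfies (S).

A section of $S^j\Omega_X\otimes A$ is a section of $S^jf^*\Omega_T\otimes A$ with a pole of some order $k\geq0$ along $R$.
In local coordinates $f$ is given by $z=w^2$, and $dw=dz/2w$.
So if $k>0$, the leading polar coefficient is divisible by $dz^k$.
Since $\Omega_T$ is trivial and $N_{B/T}\simeq\sO_R(2R)$, we obtain a non-zero section of a direct sum of copies of $A\otimes\sO_R(-kR)$.
The bundle $\sO_R(R)$ is ample and $\dim R>0$, so $k\leq k_0$ for some $k_0$ depending only on $A$. Hence
$$
h^0(X,S^j\Omega_X\otimes A)\leq\binom{j+n-1}{n-1}\,h^0\bigl(X,A\otimes\sO_X(k_0R)\bigr),
$$
and $N_A(m)\leq Cm^n$.

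(b) The exponent in Theorem \ref{theoremgrowth}(1) is attained by abelian varieties.
For the product of a curve of genus at least two with an abelian variety, $N_A(m)$ grows like $m^{d+1}$. So one cannot have $a>1$ in Theorem \ref{theoremgrowth}(3) in general.

(c) The hypothesis (S) is not necessary for $\pi_1(X)$ to be abelian: by Theorem \ref{theoremabelian} it fails for smooth ample divisors in abelian varieties of dimension at least three.
\end{remark}

\section{K\"ahler hyperbolic manifolds} \label{sectionhyperbolic}

In this section $X$ is K\"ahler hyperbolic and $\Gamma=\pi_1(X)$.
Then $X$ is projective \cite{Gro91}.
Since a K\"ahler form is exact on $\upX$, the universal cover has no compact subvarieties of positive dimension. So $d=n$ and $\sE=\Omega_X$.
We fix a K\"ahler form $\omega$ on $X$ with a bounded primitive on $\upX$, and rescale it so that $\omega\geq\lambda\theta$, with $\lambda$ as in Lemma \ref{lemmapotential}.

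\subsection{The radius of $B_m$}

We start with a version of Gromov's spectral gap argument which is uniform in a closed positive form.

\begin{lemma} \label{lemmapoincare}
There is $C>0$ such that for every smooth closed semipositive $(n-1,n-1)$-form $T$ on $\upX$ and every real Lipschitz function $f$ with compact support,
$$
\int f^2\,\omega\wedge T\leq C\int df\wedge d^cf\wedge T .
$$
\end{lemma}

\begin{proof}
Write $\omega=d\zeta$ with $\zeta$ bounded. By Stokes' theorem and the Cauchy--Schwarz inequality for $T$,
$$
\int f^2\,\omega\wedge T=-2\int f\,df\wedge\zeta\wedge T
\leq C\Bigl(\int f^2\,\omega\wedge T\Bigr)^{1/2}\Bigl(\int df\wedge d^cf\wedge T\Bigr)^{1/2}. \qedhere
$$
\end{proof}

\begin{proposition} \label{propositionradius}
For every $\delta\in(0,1)$ there are $c,C>0$ such that for large $m$, at least $c\,m^n$ elements of $B_m$ have word length at most $Cm^\delta$.
\end{proposition}

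\begin{proof}
In this proof the constants may depend on $\delta$. Set
$$
u:=-w_{m,e^{-m}},\qquad\alpha:=\omega-dd^cu .
$$
The function $u$ is smooth with compact support in $G_m$, and $\alpha\geq0$ by Lemma \ref{lemmapotential}.
By the definition of $u$ and \eqref{equationschwarz} we have, for large $m$,
\begin{equation} \label{equationdepth}
0\leq u\leq Cm\ \text{ on }\upX,\qquad u\geq cm\ \text{ on }U .
\end{equation}

Smoothing the distance to $x_0$ with a $\Gamma$-invariant partition of unity, we obtain a smooth function $\varrho\geq0$ on $\upX$ which differs from this distance by a bounded amount, and such that $d\varrho$ and $dd^c\varrho$ are bounded.
For $R\geq1$ set $\eta=e^{-\varrho/R}$ and
$$
I_j(p):=\int\eta\,u^p\,\alpha^j\wedge\omega^{n-j},\qquad Q:=\int_{G_m}\eta\,\alpha^n .
$$
The constants below do not depend on $R$.

{\em Step 1. For $j<n$, $p>1$ and $R\geq R_0(p)$ we have $I_j(p)\leq C_p\,I_{j+1}(p-1)$.}

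Set $T=\alpha^j\wedge\omega^{n-1-j}$, $I=I_j(p)$ and
$$
J=\int_{\{u>0\}}\eta\,u^{p-2}\,du\wedge d^cu\wedge T .
$$
Since $u$ is smooth, non-negative and compactly supported, $|du|^2/u$ is bounded.
Thus $J$ is finite, and $u^{p/2}$ and $u^{p-1}d^cu$ are Lipschitz.
Lemma \ref{lemmapoincare} applied to $f=\eta^{1/2}u^{p/2}$ gives
$$
I\leq C_pJ+CR^{-2}I ,
$$
so $I\leq C_pJ$ for large $R$.
Applying Stokes' theorem to $\eta\,u^{p-1}d^cu\wedge T$ and using $-dd^cu\leq\alpha$, we get
\begin{align*}
(p-1)J&=-\int\eta\,u^{p-1}\,dd^cu\wedge T-\int u^{p-1}\,d\eta\wedge d^cu\wedge T\\
&\leq I_{j+1}(p-1)+CR^{-1}\sqrt{IJ} .
\end{align*}
For large $R$ the last term is at most $(p-1)J/2$, and Step 1 follows.

Iterating Step 1 and using \eqref{equationdepth}, we obtain for $R\geq R_0$ and all $j<n$
\begin{equation} \label{equationiterate}
I_j(n-j+\delta)\leq C\,I_n(\delta)\leq Cm^\delta Q .
\end{equation}
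By \eqref{equationdepth} we also have $I_0(n+\delta)\geq c\,m^{n+\delta}$, hence
\begin{equation} \label{equationmass}
Q\geq c\,m^n .
\end{equation}

{\em Step 2. From the Monge--Amp\`ere mass to the volume.}

Integration by parts and $|dd^c\eta|\leq C\eta/R$ give
$$
Q-\int_{G_m}\eta\,\omega^n=-\sum_{j<n}\int u\,dd^c\eta\wedge\alpha^j\wedge\omega^{n-1-j}
\leq\frac CR\sum_{j<n}I_j(1).
$$
We have $u\leq1+u^{n-j+\delta}$. Moreover, by Stokes' theorem and \eqref{equationupper},
$$
\int_{G_m}\alpha^j\wedge\omega^{n-j}=\int_{G_m}\omega^n\leq Cm^n .
$$
Together with \eqref{equationiterate} and \eqref{equationmass} this shows that
$$
I_j(1)\leq Cm^n+Cm^\delta Q\leq Cm^\delta Q .
$$
Choose $R=C_2m^\delta$ with $C_2$ sufficiently large. Then
$$
\int_{G_m}\eta\,\omega^n\geq Q/2\geq c\,m^n .
$$

{\em Step 3. Conclusion.}

By the \v{S}varc--Milnor lemma we have $\varrho\geq c|\gamma|-C$ on $\gamma D$, where $|\gamma|$ is the word length. Step 2 thus gives
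$$
\sum_{\gamma\in B_m}e^{-c|\gamma|/R}\geq c'm^n
$$
for some $c'>0$.
By \eqref{equationupper} the terms with $|\gamma|>C_3R$ contribute at most $Ce^{-cC_3}m^n$, which is less than $c'm^n/2$ if $C_3$ is large.
The other terms are at most $1$, so there are at least $c'm^n/2$ of them.
\end{proof}

\subsection{Proof of Theorem \ref{theorembig}}

Let $s$ be the exponent in Definition \ref{definitionRD}, and fix $\delta\in(0,1)$ with $2s\delta<1$.
By Proposition \ref{propositionradius} there is a subset $B\subset B_m$ with $|B|\geq c\,m^n$ whose elements have length at most $Cm^\delta$.
The convolution $f=\mathbf 1_{B^{-1}}*\mathbf 1_B$ is supported on $B^{-1}B$.
By the Cauchy--Schwarz inequality and rapid decay,
$$
|B|^2=\|f\|_1\leq|B^{-1}B|^{1/2}\,\|f\|_2\leq|B^{-1}B|^{1/2}\,Cm^{s\delta}\,|B| .
$$
Hence by Theorem \ref{theoremsets}(3)
\begin{equation} \label{equationmany}
N_A(2m)\geq c\,|B^{-1}B|\geq c\,m^{2n-2s\delta}.
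\end{equation}

We argue by contradiction and suppose that $\xi=\sO(1)$ is not big on the manifold $P=\PP(\Omega_X)$, which has dimension $2n-1$.
Choose a smooth very ample divisor $Z\subset P$ such that $Z-A$ is ample, where $A$ is pulled back from $X$.
Then $H^0(P,j\xi+A-Z)=0$ for all $j\geq0$: this is clear for $j=0$, and for $j>0$ a section would write $j\xi$ as the sum of an ample and an effective divisor.
Therefore
$$
h^0(X,S^j\Omega_X\otimes A)=h^0(P,j\xi+A)\leq h^0\bigl(Z,(j\xi+A)|_Z\bigr)\leq C(1+j)^{2n-2},
$$
and $N_A(2m)\leq Cm^{2n-1}$. Since $2s\delta<1$, this contradicts \eqref{equationmany}. $\square$

\end{document}
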